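\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\GL{{\rm GL}}
\def\Aut{{\rm Aut}}
\def\II{\mathcal I}
\def\EE{\mathcal E}
\def\WW{\mathcal W}
\def\g{\mathfrak g}
\def\p{\mathfrak p}
\def\half{\tfrac12}

\begin{document}

\title[Eisenstein modular symbols and Deligne's conjecture]{Eisenstein modular symbols and the automorphic form of Deligne's conjecture over CM-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grobner, Harris and Lin expressed the critical values of Rankin--Selberg $L$-functions of $\GL(n)\times\GL(n')$ over a CM field through periods of holomorphic forms on unitary groups, assuming a non-vanishing conjecture. We give a short proof that treats all critical points and both parities of $n-n'$ together. It uses one modular symbol, evaluated on two Eisenstein classes, and a quotient of six $L$-values in which all unknown constants cancel. The non-vanishing conjecture is not needed, and it suffices that the two highest weights be regular.
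\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The subject of this paper is the automorphic version of Deligne's conjecture, which is the first main theorem of Grobner, Harris and Lin in \cite{GHL}. Let $F$ be a CM field of degree $2d$ with a CM type $\Sigma$. Let $\Pi$ and $\Pi'$ be cohomological conjugate self-dual cuspidal representations of $\GL_n(\A_F)$ and $\GL_{n'}(\A_F)$. Write their infinity types at $\imath\in\Sigma$ as $\{z^{a_{\imath,i}}\bar z^{-a_{\imath,i}}\}_{i}$ and $\{z^{b_{\imath,j}}\bar z^{-b_{\imath,j}}\}_{j}$, with decreasing exponents. We call $\Pi$ \emph{regular} if $a_{\imath,i}-a_{\imath,i+1}\geq 2$ for all $\imath$ and $i$. This is the $1$-regularity of \cite{GHL}, and it is no condition if $n=1$.

We say that $\Pi$ \emph{descends} if it satisfies the descent hypothesis of \cite[\S 2.2]{GHL}. This asks that, for each $I\in\{0,\dots,n\}^\Sigma$, $\Pi$ be the base change of a tempered cohomological cuspidal representation of a unitary group of signatures $(n-I_\imath,I_\imath)$, whose archimedean component may be moved freely in its discrete series packet. One then has the arithmetic automorphic periods $P^{(I)}(\Pi)$, which are Petersson norms of arithmetically normalized holomorphic forms, and their coefficient field $E(\Pi)\supset F^{Gal}$. The split index $sp(k,\Pi;\Pi',\imath)$ is the number of $j$ such that $a_{\imath,i}+b_{\imath,j}<0$ for exactly $k$ values of $i$.

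\begin{thm}\label{main}
Suppose that $\Pi$ and $\Pi'$ are regular and descend.
\begin{enumerate}
\item[(i)] There are non-zero local periods $P^{(k)}(\Pi,\imath)$, for $0\leq k\leq n$ and $\imath\in\Sigma$, such that $P^{(I)}(\Pi)\sim_{E(\Pi)}\prod_{\imath}P^{(I_\imath)}(\Pi,\imath)$ for all $I$. The same holds for $\Pi'$.
\item[(ii)] For any such local periods, any critical point $s_0$ of $L(s,\Pi\times\Pi')$ and any finite set $S$ of places containing the archimedean ones,
\begin{multline*}
L^S(s_0,\Pi\times\Pi')\sim_{E(\Pi)E(\Pi')}\\
(2\pi i)^{dnn's_0}\prod_{\imath\in\Sigma}\Big[\prod_{k=0}^{n}P^{(k)}(\Pi,\imath)^{sp(k,\Pi;\Pi',\imath)}\prod_{k=0}^{n'}P^{(k)}(\Pi',\imath)^{sp(k,\Pi';\Pi,\imath)}\Big].
\end{multline*}
\end{enumerate}
Both relations are equivariant under $\Aut(\C/F^{Gal})$.
\end{thm}

This contains \cite[Thm.\ 1]{GHL}, whose hypotheses imply regularity in every case. (The factor $d$ in the exponent of $2\pi i$ is missing from the statement printed there, but it is present in the proof in \cite[\S 5.3]{GHL}.) The second main theorem of \cite{GHL}, which compares automorphic and motivic periods, is not considered here.

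The proof in \cite{GHL} has three parts. For $n\equiv n'\bmod 2$, the value at $s=1$ is taken from Lin's thesis \cite{L1}. For $n\not\equiv n'\bmod 2$, the central value is obtained from the Ichino--Ikeda formula, the local Gan--Gross--Prasad conjecture, Arthur's multiplicity formula and an evaluation of Asai $L$-values. This part assumes a conjecture on the non-vanishing of central twists. The other critical points are reached through Raghuram's theorem on ratios of consecutive values.

A later proof by the same authors with Raghuram, inspired by Chen's cross-ratio formula \cite{Che}, is announced in \cite{GHL2}. The statement given there does not assume the conjecture. It requires $5$-regularity and a separation of the two infinity types, which excludes the pairs whose only critical point is the center. Assertion (i) is due to Lin \cite{L2} when $\Pi$ is $5$-regular, or regular and subject to a non-vanishing hypothesis.

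\subsection*{About the proof}
We add Hecke characters to twists of $\Pi$ and $\Pi'$ to obtain Eisenstein representations $\tau$ of $\GL_{N+1}$ and $\tau'$ of $\GL_N$ with interlacing infinity types. The Rankin--Selberg integral of two Eisenstein series diverges in general, which is why \cite{GHL} passes to unitary groups at this point. Our main observation is that suitable vectors at two finite places kill every constant term that $\GL_N$ can see. The integral then converges. The same vectors make the relevant boundary faces acyclic, so the integral is also a rational modular symbol. Thus, up to an algebraic factor,
\[
L(\half,\tau\times\tau')=(\text{a constant attached to }\tau)(\text{one attached to }\tau')(\text{one attached to }\tau_\infty,\tau'_\infty).
\]
We never compute these constants. Let $\tau_0,\tau_0',\tau_1,\tau_1'$ be sums of Hecke characters, the first two with the infinity types of $\tau$ and $\tau'$. All constants cancel from
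\begin{equation}\label{hexagon}
\frac{L(\half,\tau\times\tau')\;L(\half,\tau_0\times\tau_1')\;L(\half,\tau_1\times\tau_0')}{L(\half,\tau_0\times\tau_0')\;L(\half,\tau\times\tau_1')\;L(\half,\tau_1\times\tau')}.
\end{equation}
Apart from $L(s_0,\Pi\times\Pi')$, this quotient involves only twists by characters, whose values are known. By using non-unitary characters we keep all twists of $\Pi$ and $\Pi'$ away from the center, so they do not vanish.

This replaces all three parts of the earlier proof, and no formula for a Whittaker period or an archimedean integral is required. The only period formulas we quote are those for $\GL_1$ and $\GL_n\times\GL_1$, which \cite{GHL} also quotes. Besides the general theory of automorphic forms on $\GL_n$, we use temperedness and the Galois representations of $\Pi$ and $\Pi'$, the archimedean non-vanishing theorem of Jin, Liu and Sun \cite{JLS}, and Katz's $p$-adic measure.

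Several ideas are borrowed. Completing both representations by characters, and the term ``piano position'', come from \cite{GHL}. Cancelling constants in a cross-ratio, and the use of non-unitary Eisenstein classes, come from \cite{Che}. The modular symbol is that of \cite{KMS}. Modular symbols of Eisenstein series on $\GL_2$ were studied by Stevens \cite{St}, and smoothing at an auxiliary prime is familiar from Eisenstein cocycles; see \cite{BCG}. Our test vectors are Howe vectors, and the property of them that we exploit is related to the stability condition of \cite{NV}. The exchange of archimedean components in \S\ref{s:fact} is Lin's \cite{L2}. Deducing non-vanishing from a $p$-adic $L$-function is a known device; see \cite{DJR}.

\subsection*{The notation ``$\sim$'' and Galois equivariance}
Each quantity $x$ to which we apply $\sim$ is built from $L$-values and periods of finitely many representations. Replacing these representations by their $\sigma$-conjugates gives a number $x(\sigma)$. We write $x\sim y$ if $y(\sigma)\neq0$ and
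\[
\sigma(x/y)=x(\sigma)/y(\sigma)\qquad\text{for all }\sigma\in\Aut(\C/F^{Gal}).
\]
We prove the relations of Thm.\ \ref{main} in this sense, and the proof applies equally to each $\Aut(\C)$-conjugate of $(\Pi,\Pi')$. In those relations $x(\sigma)/y(\sigma)$ depends only on the restriction of $\sigma$ to the indicated field $E\supset F^{Gal}$. It is therefore fixed by $\Aut(\C/\sigma(E))$, and so lies in $\sigma(E)$. This gives the equivariant relation $\sim_E$ of \cite[\S 1.4]{GHL}. From now on $\sigma$ denotes an element of $\Aut(\C/F^{Gal})$.

\numberwithin{equation}{section}
\section{Preliminaries}

We write $\A$ and $\A_f$ for the adeles and finite adeles of $F$. An $L$-function without superscript is the product over all finite places.

\subsection{Blocks and their points}\label{s:blocks}
A \emph{block} is a representation given as $\pi=\pi_0\|\cdot\|^x$, where $x\in\half\Z$ and $\pi_0$ is either an algebraic Hecke character or a cohomological conjugate self-dual cuspidal representation of some $\GL_r(\A)$. Its local components are essentially tempered \cite[Thm.\ 1.2]{Car}. We put ${}^\sigma\pi={}^\sigma\pi_0\|\cdot\|^x$. Since $\sigma$ fixes $F^{Gal}$, this block has the same archimedean component as $\pi$ \cite[Thm.\ 3.13]{Clo}.

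We record a character $z^p\bar z^{-q}$ of $\C^\times$ by the \emph{point} $(p,q)$, and call $p-q$ its \emph{weight}. We say that $(p,q)$ is \emph{below} $(p',q')$, written $(p,q)<(p',q')$, if $p<p'$ and $q<q'$.

The infinity type of a block $\pi$ of degree $r$ consists of $r$ totally ordered points at each $\imath\in\Sigma$. Either all of them are \emph{integral} (in $\Z^2$) or all are \emph{half-integral} (in $(\half+\Z)^2$). They have a common weight $w(\pi)\in\Z$, and $\pi\|\cdot\|^{-w(\pi)/2}$ is unitary. The points of $\pi^\vee$ are the negatives of those of $\pi$. Conversely, choose one point at each $\imath$, all of the same weight and all integral or all half-integral. By Weil's description of algebraic Hecke characters of a CM field, these are the points of a block of degree one. We call such a block a \emph{character}.

\subsection{Critical points}
Let one of the blocks $\pi,\pi'$ be integral and the other half-integral. The $L$-factor of $z^p\bar z^{-q}$ is $\Gamma_\C(s+\max(p,-q))$. Hence $\half$ is critical for $L(s,\pi\times\pi')$ exactly when, at every $\imath$, each point of $\pi$ is below or above each point of $\pi'^\vee$. We then call $(\pi,\pi')$ a \emph{critical pair}.

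Twisting by $\|\cdot\|^t$ moves points by $(t,-t)$. So in a critical pair $\pi'^\vee$ is not such a twist of $\pi$, and $L(s,\pi\times\pi')$ is entire. Moreover,
\begin{equation}\label{noncentral}
L(\half,\pi\times\pi')\neq0\qquad\text{if }w(\pi)\neq w(\pi'^\vee).
\end{equation}
Indeed, in the unitary normalization this is a value at some $s\geq1$ or $s\leq0$. In the first case it is non-zero by \cite{JS,Sh}. The second case follows by the functional equation, as both archimedean factors are finite.

At a finite place $v$, the inverse of $L_v(s,\pi\times\pi')$ is a polynomial in $q_v^{1/2-s}$. Applying $\sigma$ to its coefficients gives the polynomial of $({}^\sigma\pi,{}^\sigma\pi')$; see \cite[Lem.\ 4.6]{Clo} and \cite[Prop.\ 3.17]{R}. In particular,
\begin{equation}\label{localrat}
L_v(\half,\pi\times\pi')^{-1}\sim1.
\end{equation}

\subsection{Chains and the piano position}
\begin{defn}
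A \emph{chain} of degree $m$ is a list $\tau=(\pi_1,\dots,\pi_r)$ of blocks of total degree $m$ such that, at each $\imath$, its $m$ points are distinct, are totally ordered and have coordinates in $\frac{m-1}2+\Z$. Chains $\tau,\tau'$ of degrees $N+1,N$ are in \emph{piano position} if at each $\imath$ the points $x_k$ of $\tau$ and $y_k$ of $\tau'^\vee$ alternate:
\begin{equation}\label{piano}
x_1<y_1<x_2<\dots<y_N<x_{N+1}.
\end{equation}
\end{defn}

Duals and conjugates of chains are taken block by block. We put $L(s,\tau\times\tau')=\prod L(s,\pi\times\pi')$, the product running over $\pi\in\tau$ and $\pi'\in\tau'$. In piano position all these pairs $(\pi,\pi')$ are critical.

\section{Periods and twists by Hecke characters}

\subsection{Two known formulas}
For an algebraic Hecke character $\chi$, let $\check\chi=(\chi^c)^{-1}$, and let $p(\chi,\Psi)$ denote the CM-periods of \cite[\S 1]{H93}. Up to $\sim$, they are multiplicative in $\chi$ and in the set of embeddings $\Psi$. The following results are due to Blasius (\cite{Bl}, \cite[Prop.\ 1.8.1]{H93}) and to Harris and Guerberoff--Lin (\cite[Thm.\ 3.5.13]{H97}, \cite{GL}, \cite[Thm.\ 7.1]{H21}). We state them in the form in which \cite[\S\S 2.1, 5.3]{GHL} quotes them.

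\begin{thm}\label{known}
Let $\chi$ be an algebraic Hecke character of infinity type $z^{a_\imath}\bar z^{b_\imath}$ at $\imath\in\Sigma$. Let $S$ be a finite set containing the archimedean places and the places where the data ramify.
\begin{enumerate}
\item[(a)] If $m$ is critical for $\chi$, then $L^S(m,\chi)\sim(2\pi i)^{dm}p(\check\chi,\Psi_\chi)$, where
$\Psi_\chi=\{\imath: a_\imath<b_\imath\}\cup\{\bar\imath: a_\imath>b_\imath\}$.
\item[(b)] If $\Pi$ descends and $m$ is critical for $\Pi\otimes\chi$, then
\[
L^S(m,\Pi\otimes\chi)\sim(2\pi i)^{dnm}P^{(I)}(\Pi)\prod_{\imath\in\Sigma}p(\check\chi,\imath)^{I_\imath}p(\check\chi,\bar\imath)^{n-I_\imath},
\]
where $I_\imath=\#\{i:2a_{\imath,i}+a_\imath-b_\imath<0\}$.
\end{enumerate}
\end{thm}

\subsection{The expected period of a critical pair}
Fix a square root of $2\pi i$. For a block $\pi=\Pi\|\cdot\|^x$, where $\Pi$ descends, put $P^{(I)}(\pi)=(2\pi i)^{dnx}P^{(I)}(\Pi)$. For a character $\pi=\chi\|\cdot\|^x$, put $P^{(I)}(\pi)=\prod_\imath P^{(I_\imath)}(\pi,\imath)$, with
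\[
P^{(1)}(\pi,\imath)=(2\pi i)^xp(\check\chi,\imath),\qquad P^{(0)}(\pi,\imath)=(2\pi i)^xp(\check\chi,\bar\imath).
\]
Let $(\pi,\pi')$ be a critical pair of such blocks, of degrees $r$ and $r'$. Let $I(j)_\imath$ be the number of points of $\pi$ below the $j$-th point of $\pi'^\vee$ at $\imath$. Define
\[
P(\pi|\pi')=\prod_{j=1}^{r'}P^{(I(j))}(\pi),\qquad D(\pi,\pi')=(2\pi i)^{drr'/2}P(\pi|\pi')P(\pi'|\pi).
\]
Comparable points are ordered by the sums of their coordinates. Hence the two parts of Thm.\ \ref{known} say that
\begin{equation}\label{twist}
L^S(\half,\pi\times\pi')\sim D(\pi,\pi')\qquad\text{if $\pi$ or $\pi'$ is a character.}
\end{equation}
We extend $P(\cdot|\cdot)$ and $D$ to chains, multiplicatively in both arguments.

\begin{lem}\label{indep}
Let $\tau,\tau'$ be in piano position. Let $\pi\in\tau$ be a block whose periods factor, that is, $P^{(I)}(\pi)\sim\prod_\imath P^{(I_\imath)}(\pi,\imath)$ for all $I$. Then $P(\pi|\tau')$ is independent of $\tau'$ up to $\sim$. The same holds with $\tau$ and $\tau'$ interchanged.
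\end{lem}

\begin{proof}
We have $P(\pi|\tau')\sim\prod_\imath\prod_{k}P^{(n_{\imath,k})}(\pi,\imath)$, where $n_{\imath,k}$ counts the points of $\pi$ below $y_k$. By \eqref{piano}, these are the points of $\pi$ among $x_1,\dots,x_k$. For $\pi'\in\tau'$ one counts instead the points of $\pi'^\vee$ above $x_k$, which are those among $y_k,\dots,y_N$.
\end{proof}

\section{A modular symbol for two Eisenstein classes}

This section proves the following theorem.

\begin{thm}\label{symbol}
Fix $N\geq1$ and $\sigma$. One can attach a number $c(\tau)\neq0$ to each chain of degree $N$ or $N+1$, and a number $\Omega\neq0$, depending only on the points, to each pair $(\tau,\tau')$ in piano position, so that the following holds. If there are finite places $v_1\neq v_2$ such that
\begin{equation}\label{aux}
L_{v_1}(\half,\tau\times\tau')\quad\text{and}\quad L_{v_2}(\half,\tau^\vee\times\tau'^\vee)\quad\text{are finite,}
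\end{equation}
then
\[
\sigma\big(\Omega\,L(\half,\tau\times\tau')\big)=c(\tau)\,c(\tau')\,\Omega\,L(\half,{}^\sigma\tau\times{}^\sigma\tau').
\]
\end{thm}

\subsection{Eisenstein classes}
Let $\tau=(\pi_1,\dots,\pi_r)$ be a chain of degree $m$, ordered so that $w(\pi_1)\geq\dots\geq w(\pi_r)$. Let $\II(\tau)$ be the representation of $\GL_m(\A)$ obtained by normalized induction from $\pi_1\otimes\dots\otimes\pi_r$ on a standard parabolic $Q$. Fix a non-trivial character $\psi$ of $F\backslash\A$.

The quotient of two characters in the infinity type of $\tau$ at $\imath$ has the form $z^a\bar z^b$ with $ab<0$. So $\II(\tau)_\infty$ is an irreducible principal series. We identify it with its Whittaker model $\WW$, which depends only on the points. Let $\EE$ be the irreducible algebraic representation of $R_{F/\Q}\GL_m$ whose dual has the infinitesimal character of $\WW$. We fix a model of $\EE$ over $F^{Gal}$. Put $K_m=U(m)^d$ and $b_m=dm(m-1)/2$. Then $H^k(\g,\R_{>0}K_m;\WW\otimes\EE)$ is zero for $k<b_m$ and is a line for $k=b_m$; see \cite[III.3.3]{BW} and \cite[\S 1.1]{JLS}. Fix a cocycle $\kappa$ spanning this line, chosen as a product over $\Sigma$.

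Let $X_m(K)=\GL_m(F)\backslash\GL_m(\A)/\R_{>0}K_mK$, and let $H^*(X_m,\EE)$ be the limit over $K$ of the Betti cohomology groups. The automorphism $\sigma$ acts on it semilinearly and commutes with $\GL_m(\A_f)$. Let $H(\tau)\subset H^{b_m}(X_m,\EE)$ consist of the classes that, at almost all places, are spherical Hecke eigenvectors with the eigenvalues of $\II(\tau)$. Because the points have coordinates in $\frac{m-1}2+\Z$, $\sigma$ carries these eigenvalues to those of $\II({}^\sigma\tau)$. Thus $\sigma H(\tau)=H({}^\sigma\tau)$.

\begin{lem}\label{eis}
Eisenstein series realize $\II(\tau)=\WW\otimes\II(\tau)_f$ as a space of automorphic forms $\varphi(W,f)$. The Whittaker coefficient of $\varphi(W,f)$ is $W\cdot W_f$, where $W_f(g)=\lambda(gf)$ for a non-zero Whittaker functional $\lambda$ on $\II(\tau)_f$. If $\omega(f)$ is the closed differential form obtained from $\kappa$ by $W\mapsto\varphi(W,f)$, then $f\mapsto[\omega(f)]$ is an isomorphism $\II(\tau)_f\to H(\tau)$.
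\end{lem}

\begin{proof}
No $\pi_i$ is a twist of another $\pi_j$ by a power of the norm, since all points are distinct and comparable. The inducing datum lies in the closed positive chamber. So the rank-one global intertwining operators are holomorphic there, and hence so are the constant terms and the Eisenstein series \cite[IV.1, IV.3]{MW}. The Whittaker coefficient is a product of local Jacquet integrals, whose unramified part is $\prod_{i<j}L^S(1,\pi_i\times\pi_j^\vee)^{-1}$ \cite[Ch.\ 7]{Sh}. These $L$-functions have no pole, so $\lambda\neq0$.

By Franke's theorem \cite[Thm.\ 18]{Fr}, $H^*(X_m,\EE)$ is the relative Lie algebra cohomology of the space of automorphic forms. That space is a direct sum over cuspidal supports \cite[Thm.\ 1.4]{FS}, and different supports have different systems of Hecke eigenvalues \cite{JS}. As there are no poles, the summand $\mathcal A_\tau$ with support $\tau$ is spanned by the derivatives of our Eisenstein series with respect to the inducing parameter.

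Take the constant term along $Q$ and project it to the cuspidal component $\bigotimes\pi_i$. The terms belonging to non-trivial Weyl elements disappear, again because the $\pi_i$ are not twists of each other. We obtain an isomorphism
\[
\mathcal A_\tau\cong{\rm Ind}_Q\big(\textstyle\bigotimes\pi_i\otimes V\big).
\]
Here $V$ is the space of polynomials on $\mathfrak a=\mathfrak a_Q/\mathfrak a_{\GL_m}$, and the constants correspond to $\II(\tau)$. By Shapiro's lemma and Kostant's theorem, as in \cite[III.3.3]{BW}, the cohomology of this module is $M^*\otimes H^*(\mathfrak a,V)$, and that of $\II(\tau)$ is $M^*\otimes H^*(\mathfrak a,\C)$, with the same graded space $M^*$. So $M^*$ starts in degree $b_m$. Since $H^0(\mathfrak a,V)=\C$, the inclusion $\II(\tau)\subset\mathcal A_\tau$ induces an isomorphism in that degree.
\end{proof}

We may therefore define a $\sigma$-linear equivariant bijection $f\mapsto{}^\sigma\!f$ from $\II(\tau)_f$ to $\II({}^\sigma\tau)_f$ by
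\begin{equation}\label{conj}
\sigma[\omega(f)]=[\omega({}^\sigma\!f)].
\end{equation}

\subsection{Zeta integrals at the finite places}
Let $G=\GL_{N+1}$ act on the space with basis $e_1,\dots,e_{N+1}$. Let $H=\GL_N$ be the subgroup that fixes $e_{N+1}$ and preserves $F^N=\langle e_1,\dots,e_N\rangle$. Let $U$ and $U_H$ be the upper unipotent subgroups. We use $\psi$ for Whittaker functions on $G$ and $\psi^{-1}$ on $H$. At finite places, compact open subgroups are given rational volumes.

Let $u\in\widehat\Z^\times$ satisfy $\sigma(\psi(x))=\psi(ux)$ on $\A_f$, and put $t={\rm diag}(u^{-N},\dots,u^{-1})\in H(\A_f)$. For a chain $\tau$ on $G$ or on $H$, the map ${}^\sigma\!f\mapsto\sigma(W_f(t))$ is a non-zero Whittaker functional on $\II({}^\sigma\tau)_f$. Such functionals are unique up to a scalar, because the inducing representations are generic. This defines the number $c(\tau)\neq0$:
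\[
W_{{}^\sigma\!f}(g)=c(\tau)\,\sigma(W_f(tg)).
\]

Now let $\tau,\tau'$ be in piano position. For a finite place $v$, put
\[
Z_v(s,W,W')=\int_{U_H(F_v)\backslash H(F_v)}W(h)W'(h)|\det h|^{s-1/2}\,dh.
\]
The representations $\II(\tau)_v$ and $\II(\tau')_v$ are induced of Langlands type. By \cite[2.7, 3.1, 9.4]{JPSS}, these integrals span $L_v(s,\tau\times\tau')\,\C[q_v^{\pm s}]$ and satisfy the local functional equation. Let $Z^\natural(f,f')$ be the bilinear form on $\II(\tau)_f\times\II(\tau')_f$ given by the value of $\prod_{v\nmid\infty}Z_v/L_v$ at $s=\half$, for the functions $W_f$ and $W_{f'}$.

Each $Z_v$ is a Laurent series in $q_v^{1/2-s}$ whose coefficients are finite rational combinations of values of $WW'$. The substitution $h\mapsto th$ preserves the measure and $|\det h|$. Together with the rationality of the local $L$-factors, this gives
\begin{equation}\label{zeta}
Z^\natural({}^\sigma\!f,{}^\sigma\!f')=c(\tau)c(\tau')\,\sigma(Z^\natural(f,f')).
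\end{equation}

For a subspace $V$, let $U_V\subset G$ be the unipotent radical of its stabilizer.

\begin{lem}\label{test}
Assume \eqref{aux}. There are $f,f'$ with $Z^\natural(f,f')\neq0$ such that a neat compact open subgroup $K=K_{v_1}K_{v_2}K^{v_1,v_2}$ of $G(\A_f)$ acts on $f$ by a character $\theta$ with the following properties.
\begin{enumerate}
\item[(C1)] $\theta$ is non-trivial on $K_{v_1}\cap U_V$ for each non-zero subspace $V\subset F_{v_1}^N$.
\item[(C2)] $\theta$ is non-trivial on $K_{v_2}\cap U_V$ for each proper subspace $V\subset F_{v_2}^{N+1}$ containing $e_{N+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We choose $f$ and $f'$ place by place. Away from $v_1$ and $v_2$, take any vectors with $Z_v/L_v\neq0$ at $\half$, spherical almost everywhere. Take $K^{v_1,v_2}$ small enough to fix them and to make $K$ neat.

\emph{The place $v_1$.} Let $\mathcal O\supset\p$ be the valuation ring and its maximal ideal. Choose local vectors $f^\circ,f'^\circ$ whose Whittaker functions equal $1$ at the identity. For large $M$ they are fixed by $J=1+\p^M{\rm Mat}_{N+1}(\mathcal O)$ and by $J\cap H$ respectively. Choose $\delta$ so that $x\mapsto\psi(\delta x)$ has conductor $\p^{2M}$. For large $M$ we have $|\delta|\geq1$. Put $K_{v_1}=J$ and
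\[
\theta(k)=\psi\big(\delta\textstyle\sum_ik_{i,i+1}\big),\qquad h_0={\rm diag}(\delta^N,\dots,\delta)\in H.
\]
Then $\theta$ is a character of $J$, and $h_0^{-1}f^\circ$ is fixed by the lower triangular matrices in $J$. Its projection $f$ to the $\theta$-eigenspace is therefore the average of $\theta(k)^{-1}kh_0^{-1}f^\circ$ over $k\in J\cap U$. For these $k$ we have $\theta(k)=\psi(h_0kh_0^{-1})$, so $W_f(h_0)=1$. In the same way we get a $\theta^{-1}$-eigenvector $f'$ for $J\cap H$ with $W_{f'}(h_0)=1$.

Suppose that $W_f(h_0h)\neq0$, where $h\in\GL_j\subset H$. For $x\in(\p^M)^j$, let $n(x)\in J$ be the unipotent matrix with $x$ at the top of column $j+1$. From $hn(x)=n(hx)h$ we get $\psi(\delta x_j)=\psi(\delta(hx)_j)$. So the last row of $h$ is congruent to $(0,\dots,0,1)$ modulo $\p^M$, and
\[
h\in(U\cap\GL_j)\,\GL_{j-1}\,(J\cap\GL_j).
\]
By descending induction on $j$, the restriction of $W_f$ to $H$ is supported on $U_Hh_0(J\cap H)$. There $W_fW_{f'}=1$. Thus $Z_{v_1}(s)$ is a non-zero monomial in $q_{v_1}^{-s}$, and $Z_{v_1}/L_{v_1}\neq0$ at $\half$ by \eqref{aux}.

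To check (C1), write $\theta(1+y)=\psi(\delta\,{\rm tr}(\xi y))$, where $\xi e_i=e_{i+1}$ and $\xi e_{N+1}=0$. Let $\bar V$ be the reduction of $V\cap\mathcal O^{N+1}$ modulo $\p$. If $\theta$ were trivial on $J\cap U_V$, then $\xi$ would be orthogonal to ${\rm Lie}\,U_{\bar V}$ for the trace form, so it would preserve $\bar V$. But every non-zero $\xi$-stable subspace contains $e_{N+1}$, and $\bar V$ does not.

\emph{The place $v_2$.} Put $g^*={}^tg^{-1}$ and $\widetilde W(g)=W(w_0g^*)$, where $w_0$ is the longest Weyl element of the group in question. Apply the construction above to the two representations composed with $g\mapsto g^*$, whose Whittaker functions are the $\widetilde W$. It makes $Z_{v_2}(1-s,\widetilde W_f,\widetilde W_{f'})$ a non-zero monomial. By the local functional equation, $Z_{v_2}/L_{v_2}$ is then a non-zero monomial times $L_{v_2}(1-s,\tau^\vee\times\tau'^\vee)^{-1}$. This is non-zero at $\half$ by \eqref{aux}. Finally, $U_V^*=U_{V^\perp}$ for the standard bilinear form, so (C1) turns into (C2).
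\end{proof}

\subsection{A class with compact support}
Let $(K,\theta)$ satisfy (C1) and (C2). Then so does $(K,\sigma\circ\theta)$. Put $X=X_{N+1}(K)$. The $\theta$-eigenspace of $H^*(X_{N+1},\EE)$ is $H^*(X,\EE_\theta)$, where $\EE_\theta$ is $\EE$ twisted by the rank-one local system attached to $\theta$. For a compact open $K_H\subset H(\A_f)\cap\ker\theta$, put
\[
Y=H(F)\backslash H(\A)/K_NK_H.
\]
This is an oriented manifold of dimension $dN^2=b_{N+1}+b_N$. It maps to $X$ and to $X_N(K_H)$, and $\EE_\theta$ pulls back to $\EE$. Let $\EE'$ be the coefficient module of $\tau'$. By \eqref{piano} and the branching law, there is a non-zero $H$-invariant pairing $\EE\otimes\EE'\to\C$ defined over $F^{Gal}$. We fix one and use it in all products below.

\begin{prop}\label{compact}
There is a map $\rho_\theta:H^*(X,\EE_\theta)\to H^*_c(Y,\EE)$ with $\sigma\rho_\theta=\rho_{\sigma\circ\theta}\,\sigma$ and the following property. If $f\in\II(\tau)_f$ is a $\theta$-eigenvector and $f'\in\II(\tau')_f$ is fixed by $K_H$, then each $\varphi(W,f)$ is rapidly decreasing on $H(F)\backslash H(\A)$, and
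\[
\int_Y\rho_\theta[\omega(f)]\cup[\omega(f')]=\int_Y\omega(f)\wedge\omega(f').
\]
\end{prop}

\begin{proof}
\emph{Step 1: the ends of $Y$.} For $0\leq k\leq N$, let $B_k$ be the Borel subgroup of $G$ attached to the ordered basis $e_1,\dots,e_k,e_{N+1},e_{k+1},\dots,e_N$. It contains the upper triangular subgroup of $H$. Each maximal parabolic containing $B_k$ is the stabilizer of a subspace $V$ with $V\subset F^N$ or $e_{N+1}\in V$. For such $V$ and any $h\in H(\A_f)$, conditions (C1) and (C2) show that
\begin{equation}\label{nontriv}
\theta\text{ is non-trivial on }K\cap h^{-1}U_V(\A_f)h.
\end{equation}
Let $X^\flat$ be the open subset of the Borel--Serre compactification \cite{BS} of $X$ obtained by adding the faces attached to the pairs $(Q,h)$, where $Q$ is a proper parabolic containing some $B_k$ and $h\in H(\A_f)$.

By reduction theory, $Y$ is covered by finitely many sets $\mathfrak S\times\{h\}$, with $\mathfrak S$ a Siegel set of $H$. Write ${\rm diag}(a_1,\dots,a_N)$, with $a_i>0$, for the split component of an element of $\mathfrak S$, and put $a_0=\infty$, $a_{N+1}=0$. The $N+1$ pieces of $\mathfrak S$ defined by $a_k\geq1\geq a_{k+1}$ cover $\mathfrak S$. The $k$-th piece lies in a Siegel set of $G$ for $B_k$, which is relatively compact in the corner of $B_k$. The inverses $t_1,\dots,t_N$ of the simple roots of $B_k$ are the boundary coordinates of this corner, and they are also coordinates on the group of the $(a_1,\dots,a_N)$. Hence the image of $Y$ is relatively compact in $X^\flat$, and each neighborhood of $\partial X^\flat$ contains the image of the complement of a compact subset of $Y$. Pullback therefore gives a map
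\begin{equation}\label{pull}
H^*(X^\flat,\partial X^\flat;\EE_\theta)\longrightarrow H_c^*(Y,\EE).
\end{equation}

\emph{Step 2: the boundary is acyclic.} Let $U_Q$ be the unipotent radical of $Q$. The face attached to $(Q,h)$ is fibered by compact nilmanifolds with fundamental group $\Lambda=U_Q(F)\cap hKh^{-1}$. By \eqref{nontriv} and the density of $U_Q(F)$ in $U_Q(\A_f)$, $\theta$ defines a non-trivial character of finite order of $\Lambda$. Such a character has no cohomology. Indeed, by Nomizu's theorem, restriction from $\Lambda$ to a subgroup of finite index is an isomorphism on cohomology with coefficients in $\C$.

As $\Lambda$ acts unipotently on $\EE$, the fibers have no cohomology with coefficients in $\EE_\theta^\vee$ either. So $H_c^*(\cdot,\EE_\theta^\vee)$ vanishes on each face, and hence on their finite union $\partial X^\flat$. This is an oriented topological manifold, and Poincar\'e duality gives $H^*(\partial X^\flat,\EE_\theta)=0$. Therefore
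\[
H^*(X^\flat,\partial X^\flat;\EE_\theta)\cong H^*(X^\flat,\EE_\theta)=H^*(X,\EE_\theta).
\]
Now \eqref{pull} defines $\rho_\theta$. The construction is topological, so it commutes with $\sigma$.

\emph{Step 3: decay.} Let $\varphi=\varphi(W,f)$ and $h\in H(\A_f)$, and restrict $\varphi(\,\cdot\,h)$ to a Siegel set for $B_k$. By \eqref{nontriv}, its constant term along each maximal parabolic containing $B_k$ is zero. An automorphic form minus its constant term along the $i$-th such parabolic is $O(t_i^A\prod_jt_j^{-C})$ for all $A$, with $C$ independent of $A$ \cite[I.2.10]{MW}. Taking the index $i$ for which $t_i$ is smallest, we get $\varphi=O(\prod_jt_j^A)$ for all $A$. The same holds for all right derivatives of $\varphi$. With Step 1, this proves the rapid decay on $H$.

\emph{Step 4: comparison.} Invariant frames and coordinate frames in a corner differ by matrices that, together with their inverses and derivatives, grow polynomially in the $t_j^{-1}$. By Step 3, $\omega(f)$ thus extends to a smooth form on $X^\flat$ that vanishes to infinite order on $\partial X^\flat$.

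The forms with this property make up a fine resolution of the extension by zero of $\EE_\theta$ to $X^\flat$. So do the forms that vanish near $\partial X^\flat$. In both cases, at a boundary point with $t_i=0$, integration in $t_i$ from $0$ is a contracting homotopy. Hence $\omega(f)=\omega_0+d\eta$, where $\omega_0$ vanishes near $\partial X^\flat$ and $\eta$ vanishes on it to infinite order. On $Y$, the form $\omega_0$ has compact support and represents $\rho_\theta[\omega(f)]$. The forms $\eta$ and $d\eta$ are rapidly decreasing on $Y$, while $\omega(f')$ is closed and of moderate growth. Stokes' theorem gives $\int_Yd\eta\wedge\omega(f')=0$.
\end{proof}

\subsection{Proof of Thm.\ \ref{symbol}}
Take $f,f',K,\theta$ from Lem.\ \ref{test}, and take $K_H$ small enough to fix $f'$. Let $\varphi=\varphi(W,f)$ and $\varphi'=\varphi(W',f')$.

The mirabolic subgroup of $G$ preserves $F^N$. By (C1), the constant terms of $\varphi$ along the standard maximal parabolics therefore vanish on its adelic points. This is the only property of cusp forms used in the Fourier expansion
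\[
\varphi(h)=\sum_{\gamma\in U_H(F)\backslash H(F)}(W\cdot W_f)(\gamma h),\qquad h\in H(\A);
\]
see \cite[Lectures 4, 5]{Cog}. As $\varphi'$ has moderate growth, the usual unfolding is valid for ${\rm Re}(s)\gg0$. It gives
\[
\int_{H(F)\backslash H(\A)}\varphi(h)\varphi'(h)\|\det h\|^{s-1/2}dh=Z_\infty(s,W,W')\,L(s,\tau\times\tau')\prod_{v\nmid\infty}\frac{Z_v(s)}{L_v(s)}.
\]
The left side converges for all $s$ by Prop.\ \ref{compact}. Each factor on the right is holomorphic at the critical point $\half$, so we may put $s=\half$.

Restrict $\kappa\wedge\kappa'$ to $H$ and apply the pairing $\EE\otimes\EE'\to\C$. The result is the volume form times a tensor $\sum_kW_k\otimes W_k'$ that depends only on the points. Put
\[
\Omega=\sum_kZ_\infty(\half,W_k,W'_k).
\]
The quotient $\Omega/L_\infty(\half,\tau\times\tau')$ is the product of the archimedean modular symbols. By \cite[Thm.\ 1.6(b)]{JLS}, these are non-zero for all irreducible generic cohomological representations of $\GL_{N+1}(\C)\times\GL_N(\C)$, tempered or not, whose coefficient modules admit a non-zero invariant pairing. So $\Omega\neq0$. We have shown that
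\begin{equation}\label{period}
{\rm vol}(K_H)\int_Y\rho_\theta[\omega(f)]\cup[\omega(f')]=\Omega\,L(\half,\tau\times\tau')\,Z^\natural(f,f').
\end{equation}
The same identity holds for ${}^\sigma\!f$, ${}^\sigma\!f'$ and $\sigma\circ\theta$, with the same $\Omega$. By \eqref{conj} and Prop.\ \ref{compact}, its left side is the image under $\sigma$ of the left side of \eqref{period}. Now insert \eqref{zeta} and divide by $\sigma(Z^\natural(f,f'))\neq0$. \qed

\section{Proof of the formula for the critical values}\label{s:formula}

From now on $N$ is even. Chains of degree $N+1$ are then integral, and chains of degree $N$ are half-integral. Let $s_0\in\frac{n+n'}2+\Z$ be critical for $L(s,\Pi\times\Pi')$, and put
\[
\pi=\Pi\|\cdot\|^{(n-1)/2},\qquad\pi'=\Pi'\|\cdot\|^{s_0-n/2},\qquad w=w(\pi),\qquad w'=w(\pi'^\vee).
\]
Then $\pi$ is integral, $\pi'$ is half-integral, $(\pi,\pi')$ is a critical pair, and $L(\half,\pi\times\pi')=L(s_0,\Pi\times\Pi')$.

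\subsection{Existence of auxiliary places}
\begin{lem}\label{places}
There are infinitely many places $v$ at which $L_v(s_0,\Pi\times\Pi')$ and $L_v(1-s_0,\Pi^\vee\times\Pi'^\vee)$ are both finite.
\end{lem}

\begin{proof}
At an unramified place, the Satake parameters $\alpha_i,\beta_j$ have absolute value $1$. A pole therefore requires $s_0\in\{0,1\}$ and $\alpha_i\beta_j=1$ for some $i,j$. In particular, we may assume that $n+n'$ is even.

A Tate twist $r$ of the tensor product of the $\ell$-adic representations of $\Pi$ and $\Pi'$ \cite{CH} then has Frobenius eigenvalues $\alpha_i\beta_j$. Up to a common sign, its Hodge--Tate weights at $\imath$ are the $a_{\imath,i}+b_{\imath,j}$. These are non-zero because there is a critical point. Suppose that $\det(1-r({\rm Frob}_v))=0$ for almost all $v$. By Chebotarev's theorem, $\bigwedge^{\rm even}r$ and $\bigwedge^{\rm odd}r$ have the same trace, so they have the same Hodge--Tate weights. This means that $\prod_{i,j}(1-T^{a_{\imath,i}+b_{\imath,j}})=0$ in $\Z[T^{\pm1}]$, which is false.
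\end{proof}

\subsection{Balanced families}
Consider finitely many pairs $(\tau_k,\tau_k')$ in piano position, all with the same $N$, and signs $\varepsilon_k=\pm1$. Call this family \emph{balanced} if every chain, and every pair of infinity types, occurs equally often with each sign. We say that the blocks of $\tau_k$ and those of $\tau'_k$ \emph{face} each other.

\begin{prop}\label{balanced}
Let a balanced family be given in which every block other than $\pi$ and $\pi'$ is a character; call these characters auxiliary. Assume that:
\begin{enumerate}
\item[(a)] if an auxiliary character $\chi$ faces $\pi$, then $w(\chi^\vee)\neq w$, and if it faces $\pi'$, then $w(\chi)\neq w'$;
\item[(b)] $\pi$ faces $\pi'$ in at most one pair, and that pair has sign $+1$.
\end{enumerate}
Put $R=L(\half,\pi\times\pi')/D(\pi,\pi')$ if $\pi$ faces $\pi'$, and $R=1$ otherwise. Then, after twisting the auxiliary characters by suitable characters of finite order,
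\[
R\sim\prod_kD(\tau_k,\tau'_k)^{-\varepsilon_k}.
\]
\end{prop}

\begin{proof}
Choose two finite places $v_1\neq v_2$; if $\pi$ faces $\pi'$, take them from Lem.\ \ref{places}. Choose an odd prime $\ell$ that splits completely in $F$, and an embedding $\bar\Q\subset\C_\ell$. Let $S$ be as in Thm.\ \ref{known} for all our blocks, and let it contain $v_1$, $v_2$ and the places above $\ell$. Let $\Gamma\cong\Z_\ell^e$ be the Galois group of the compositum of the $\Z_\ell$-extensions of $F$. We twist each auxiliary character $\chi$ by its own finite-order character $\nu_\chi$ of $\Gamma$. We claim that this can be done so that:
\begin{enumerate}
\item[(1)] $L(\half,\chi\chi')\neq0$ whenever two auxiliary characters $\chi,\chi'$ face each other;
\item[(2)] for every facing pair of blocks other than $(\pi,\pi')$, and for its dual, the local factors at the finite places of $S$ are finite at $\half$.
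\end{enumerate}

Let $M$ be the number of auxiliary characters. The bounded $\C_\ell$-valued measures on $\Gamma^M$ form a ring of power series, hence a domain. A non-zero measure has non-zero integral against some character of finite order. So it is enough to show that each of our finitely many conditions holds when the integral of $(\nu_\chi)_\chi$ against a certain non-zero measure does not vanish.

For (2), let $\nu$ be the total twist applied to the pair. A local factor at $v$ is infinite for only finitely many restrictions $\nu|_{F_v^\times}$. The image of $F_v^\times$ in $\Gamma$ contains an element $\gamma\neq1$, as the cyclotomic extension shows. It suffices that $\nu(\gamma)$ avoid finitely many roots of unity $\zeta$, and the measures $\delta_\gamma-\zeta\delta_1$ are non-zero.

For (1), put $\xi=\chi\chi'\|\cdot\|^{1/2}$, an algebraic Hecke character that is critical at $0$. Every CM type is ordinary at $\ell$. So the theorem of Katz and Hida--Tilouine (\cite{Ka}, \cite[Thm.\ II]{HT}; see also \cite{KS}) gives a bounded measure $\mu$ on $\Gamma$ with the following property. Let $\nu$ be an algebraic Hecke character whose $\ell$-adic avatar factors through $\Gamma$, such that $\xi\nu$ is critical at $0$ and $\Psi_{\xi\nu}=\Psi_\xi$. Then, up to non-zero constants, $\int\nu\,d\mu$ is $L(0,\xi\nu)$ times finitely many factors of the form $1-\xi\nu(\mathfrak q)$ or $1-(\xi\nu)(\mathfrak q)^{-1}N\mathfrak q^{-1}$. To see that $\mu\neq0$, take a character of infinity type $\prod_{\jmath\notin\Psi_\xi}\jmath(z)$, and let $\nu$ be a high and sufficiently divisible power of it. This $\nu$ is admissible, $L(0,\xi\nu)$ is an absolutely convergent Euler product, and the extra factors are non-zero. Finally, $\nu_\chi\nu_{\chi'}$ is the restriction of $(\nu_\chi)_\chi$ to a diagonal copy of $\Gamma$ in $\Gamma^M$, so we may use the image of $\mu$ there. This proves the claim.

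By (2) and the choice of $v_1,v_2$, every pair $(\tau_k,\tau'_k)$ satisfies \eqref{aux}. For each facing pair of blocks other than $(\pi,\pi')$, the $L$-value at $\half$ is non-zero, by (1) or by (a) and \eqref{noncentral}. It is $\sim$ its period $D$, by \eqref{twist}, \eqref{localrat} and (2). Since the family is balanced, the numbers $c(\cdot)$ and $\Omega$ of Thm.\ \ref{symbol} cancel from the alternating product, and
\[
\prod_kL(\half,\tau_k\times\tau'_k)^{\varepsilon_k}\sim1.
\]
By (b), the only factor that may vanish is in the numerator. Replace every other factor by its period.
\end{proof}

\subsection{Proof of Thm.\ \ref{main}(ii)}
Let local periods as in (i) be given. Their existence is proved independently in \S\ref{s:fact}.

\subsubsection*{Step 1: completing $\pi$ and $\pi'$}
At each $\imath$, the points of $\pi$ and $\pi'^\vee$ together are totally ordered. Suppose that two neighbors $x<x'$ belong to the same block. By regularity, $x'-x=(g,g)$ with $g\geq2$, so
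\begin{equation}\label{insert}
x<x+(\tfrac32,\tfrac12)<x'.
\end{equation}
Insert this middle point. Now integral and half-integral points alternate. The new half-integral points have weight $w+1$, and the new integral points have weight $w'+1$. Prolong the sequence at both ends by further points of these two kinds until it has the shape \eqref{piano}, with $x_1$ integral and with the same even $N$ for all $\imath$.

By \S\ref{s:blocks}, the new points can be grouped into characters. We obtain chains $\tau\ni\pi$ and $\tau'\ni\pi'$ in piano position. Grouping the points of $\pi$ and $\pi'$ into characters as well, we obtain chains of characters $\tau_0$ and $\tau_0'$ with the same points as $\tau$ and $\tau'$.

\subsubsection*{Step 2: avoiding the center}
We need a chain of characters $\tau_1'$ in piano position with $\tau$ such that no point of $\tau_1'^\vee$ has weight $w$. We also need a chain of characters $\tau_1$ in piano position with $\tau'$ that has no point of weight $w'$. If $w\neq w'$, take $\tau_1=\tau_0$ and $\tau_1'=\tau_0'$.

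Suppose that $w=w'$, which means that $s_0=\half$. Between any two neighboring points of $\tau$ there is a half-integral point of weight $w+1$. If both belong to $\pi$, use \eqref{insert}. Otherwise one of them has weight $w+1$, and we move it by $\pm(\half,\half)$ towards the other. These points define $\tau_1'^\vee$. The same construction for $\tau'^\vee$, with one more integral point of weight $w+1$ at each end, defines $\tau_1$.

\subsubsection*{Step 3: cancellation}
Consider the six pairs in \eqref{hexagon}, with sign $+1$ in the numerator and $-1$ in the denominator. Each chain occurs equally often above and below, and each pair in the numerator has the infinity types of the pair beneath it. So the family is balanced. It satisfies (a) and (b) of Prop.\ \ref{balanced} by construction.

The periods of all blocks factor. By Lem.\ \ref{indep}, $D(\tau_k,\tau_k')$ is $\sim$ the product of $(2\pi i)^{dN(N+1)/2}$, a quantity depending only on $\tau_k$, and a quantity depending only on $\tau'_k$. Hence $\prod_kD(\tau_k,\tau'_k)^{\varepsilon_k}\sim1$, and Prop.\ \ref{balanced} gives
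\[
L(s_0,\Pi\times\Pi')\sim D(\pi,\pi')=(2\pi i)^{dnn's_0}\prod_{j=1}^{n'}P^{(I(j))}(\Pi)\prod_{i=1}^{n}P^{(I'(i))}(\Pi').
\]
Here $I(j)_\imath=\#\{i:a_{\imath,i}+b_{\imath,j}<0\}$ and $I'(i)_\imath=\#\{j:a_{\imath,i}+b_{\imath,j}<0\}$. The number of $j$ with $I(j)_\imath=k$ is $sp(k,\Pi;\Pi',\imath)$, and similarly for $I'$. Factoring the periods gives the formula of the theorem for $L$. By \eqref{localrat} it holds for every $L^S$. \qed

\section{Proof of the factorization over the archimedean places}\label{s:fact}

It remains to prove Thm.\ \ref{main}(i). If $n=1$, compare parts (a) and (b) of Thm.\ \ref{known} at a non-central critical point. This identifies $P^{(I)}(\Pi)$ with a CM-period, and CM-periods factor. So let $n\geq2$. Keep $\pi$ and $w$ from \S\ref{s:formula}; no block $\pi'$ will occur.

\subsubsection*{Step 1: an exchange relation}
Let $I,J\in\{0,\dots,n\}^\Sigma$ differ at every place. Let $I',J'$ be obtained from them by exchanging their entries at one place $\imath_0$. We claim that
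\begin{equation}\label{exchange}
P^{(I)}(\Pi)P^{(J)}(\Pi)\sim P^{(I')}(\Pi)P^{(J')}(\Pi).
\end{equation}
At each $\imath$, insert the points \eqref{insert} between the points of $\pi$. Prolong the sequence to the shape \eqref{piano}, with $x_1$ integral and $N$ even, using points of weight $w+1$ and adding at least two at each end. The integral points give a chain $\tau\ni\pi$, and a chain of characters $\tau_0$ with the same points.

All half-integral points have weight $w+1$, so they can be grouped into characters in any way. For each $0\leq k\leq n$, one of them has exactly $k$ points of $\pi$ below it. Since $I_\imath\neq J_\imath$ for all $\imath$, we can group them into a chain $\tau'^\vee$ so that two characters $\chi_1,\chi_2\in\tau'$ have the indices $I$ and $J$:
\[
P(\pi|\chi_1)=P^{(I)}(\pi),\qquad P(\pi|\chi_2)=P^{(J)}(\pi).
\]
Let $\tau''$ be a chain of characters with the same grouping, except that the points of $\chi_1$ and $\chi_2$ at $\imath_0$ are exchanged.

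Give the sign $+1$ to $(\tau,\tau')$ and $(\tau_0,\tau'')$, and the sign $-1$ to $(\tau,\tau'')$ and $(\tau_0,\tau')$. All four pairs have the same infinity types, so this family is balanced, and Prop.\ \ref{balanced} applies with $R=1$. By Lem.\ \ref{indep}, the periods of all characters cancel from the alternating product of the $D$'s. What remains is $P(\pi|\tau')\sim P(\pi|\tau'')$, which is \eqref{exchange}.

\subsubsection*{Step 2: the local periods}
Fix $\imath$ and $1\leq k\leq n$. For $A\in\{0,\dots,n\}^{\Sigma\setminus\{\imath\}}$, put
\[
q_{k,\imath}(A)=P^{(k,A)}(\Pi)/P^{(0,A)}(\Pi),
\]
where the first entry is the one at $\imath$. By \eqref{exchange}, $q_{k,\imath}(A)\sim q_{k,\imath}(B)$ if $A$ and $B$ differ at every place. Since $n+1\geq3$, for any two tuples there is a third that differs from both at every place. So $q_{k,\imath}(A)\sim q_{k,\imath}(0)$ for all $A$.

Put $q_{0,\imath}(0)=1$. Changing one entry at a time, we obtain
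\[
P^{(I)}(\Pi)\sim P^{(0,\dots,0)}(\Pi)\prod_{\imath\in\Sigma}q_{I_\imath,\imath}(0).
\]
Define $P^{(k)}(\Pi,\imath)=q_{k,\imath}(0)$, multiplied by $P^{(0,\dots,0)}(\Pi)$ at one fixed place. This proves (i) and completes the proof of Thm.\ \ref{main}. \qed

\end{document}
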